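\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RE}{\mathcal{R}}
\newcommand{\Om}{\Omega}
\newcommand{\dv}{\operatorname{div}}
\def\eps{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Non-uniqueness and persistent singularities\\ in the sharp interface limit\\ of the Cahn--Hilliard equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the sharp interface limit of the Cahn--Hilliard equation, the common core of diffuse interface tumor models, beyond the first singular time of the Mullins--Sekerka flow. No assumption is made on the regularity or the multiplicity of the limit interface. We find real analytic embedded initial interfaces from which well-prepared solutions converge to a continuum of different evolutions. One of them relaxes to a flat layer. In others the layer breaks after an arbitrarily long delay. Another has a transversal self-crossing at all times outside a set of finite measure. Thus the limit is not determined by the initial interface, and it need not be smooth for almost every time, or for large times. The examples are planar and extend to every higher dimension.
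\end{abstract}

\noindent{\bf AMS (MOS) subject classification:} 35B25, 35A02, 35K35, 35R37, 49Q20, 92B05.

\section{Introduction}

In diffuse interface models of tumor growth the tumor is described by a phase variable which solves a Cahn--Hilliard equation, coupled with nutrients and possibly with a flow (see, e.g., \cite{HZO,GLSS}). Two features make these models attractive:
\begin{itemize}
\item[-] they can be solved for all times, whatever the shape of the tumor, and
\item[-] merging and splitting of the phases require no additional rule.
\end{itemize}
It is then natural to hope that, as the interface thickness $\eps$ tends to zero, they also tell us how a sharp interface continues after a singularity. This idea is used in computations as well (cf.\ \cite{Ram}).

For the Cahn--Hilliard equation the limit is the Mullins--Sekerka flow. This was derived formally in \cite{Pego} and proved in \cite{ABC} as long as the flow is smooth. Limits for all times exist in a varifold sense \cite{Chen96}. Weak solutions of the limit problem are constructed by minimizing movements in \cite{LS,Rog,HS}, and those of \cite{HS} agree with the smooth solution until it becomes singular \cite{FHLS}. Following Le \cite{Le}, Rocca and Scala \cite{RS} passed to the limit in a tumor model with gradient flow structure. Their theorem holds up to a time $T^*$, under the hypothesis that the limit interface is of class $C^3$. Two questions are left open by this literature. Is the limit determined by the initial interface after the first singularity? Can the regularity hypothesis be proved, at least for almost every time or for large times?

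The goal of this paper is to show that both answers are negative, already in the absence of reaction terms. We consider
\begin{equation}\label{CH}
\partial_t u=\Delta v,\qquad v=-\eps\Delta u+\frac{W'(u)}{\eps},\qquad W(u)=18u^2(1-u)^2,
\end{equation}
with Neumann conditions in the cylinder $\Om=(\R/2\pi\mathbb Z)\times(0,8)$. The potential is the usual quartic one, normalized so that the surface tension is $1$. The initial phase is a thin layer $\{y<b+a\phi(x)\}$ on the lower wall, or, after reflection, a thin lamella in a torus. Here $a$ is small and fixed, $b$ is the mean thickness, and one may take $\phi=-\cos x+\frac15\cos 2x$. The proof is organized in four steps.
\begin{itemize}
\item[Step 1] We show that a limit configuration which is close to a thin layer, has little excess energy and has bounded dissipation is exactly a Lipschitz graph. Where it touches the wall, the wall can pull it but cannot push it.
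\item[Step 2] We estimate the smooth flow uniformly in its distance from the wall, and find a threshold $b^*$. For $b>b^*$ the flow never touches the wall. For almost every $b<b^*$ it hits the wall with nonzero speed.
\item[Step 3] We prove that the solutions of \eqref{CH} converge to the smooth flow up to the contact, and that a contact with nonzero speed breaks the layer irreversibly in every limit.
\item[Step 4] For fixed $\eps$ the solution depends continuously on $b$. Choosing $b=b_\eps\to b^*$ suitably, we obtain from the single interface $\{y=b^*+a\phi\}$ a continuum of limits. One heals, others break arbitrarily late, and one has a self-crossing at all times outside a set of finite measure (Theorem \ref{main}).
\end{itemize}
The last limit shows that \eqref{CH} can produce evolutions which the scheme of \cite{LS} cannot (Remark \ref{flat}).

Several ideas come from earlier work. Interpolating between two families with different fates is the way non-uniqueness is obtained for mean curvature flow in $\R^3$ \cite{White,IW}; intermediate Allen--Cahn limits are constructed in \cite{DH}. Those works use the comparison principle, which is not available here. That the lack of such a principle produces contacts was exploited for surface diffusion in \cite{GI}. Step 1 relies on Tonegawa's integrality theorem \cite{Ton1,Ton2}. The sign of the force at the wall is a special case of the one-sided Gibbs--Thomson law of Sch\"atzle \cite{Sch} and R\"oger--Tonegawa \cite{RT}; the latter does not cover $H^1$ potentials, so we give a direct proof. Differentiating the dissipation in Step 2 goes back to \cite{Chen93,AFJM}. In Step 3 we use a relative energy and the splitting into times of small and large dissipation from \cite{FHLS}.

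Finally, let us delimit the result. Non-uniqueness occurs at one value of $b$ for each profile $\phi$ in an open set. It therefore cannot be avoided in one-parameter families of such layers, but generic uniqueness remains possible. We do not treat the coupling with a nutrient.

\medskip\noindent{\bf Plan of the paper.} Section \ref{setting} contains notation and estimates for layer potentials. Step 1 is carried out in Section \ref{energies} and Step 2 in Section \ref{smooth}. In Section \ref{sharp} we list our hypotheses, pass to the limit, and prove the main theorem.

\section{Space setting and notation}\label{setting}

Let $\Sc=\R/2\pi\mathbb Z$, $\Om=\Sc\times(0,8)$ and $\T=\Sc\times(\R/16\mathbb Z)$, with points $z=(x,y)$. Functions and sets in $\Om$ are extended to $\T$ by even reflection, and $\{y=0\}$ is called the axis. A function on $\Sc$ is also regarded as a function on $\Om$ independent of $y$. We write $P(E)$ for the perimeter relative to $\Om$, and
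$$(p,q)_D=\int_\Om\nabla p\cdot\nabla q,\qquad \|p\|_D^2=(p,p)_D.$$
The norm of $L^2(\Sc)$ is $\|\cdot\|$, a bar denotes a mean value, and integrals without a domain are over $\Sc$ unless their measure indicates otherwise. For $V$ with zero mean, $\|V\|_{-1}=\sup\{\int V\varphi:\|\varphi'\|\le1\}$. For $h\ge0$ we set
$$F_h=\{|y|<h(x)\},\quad \ell(r)=\sqrt{1+r^2},\quad \LL(h)=\int\ell(h'),\quad \kappa(h)=-(\ell'(h'))'.$$

\paragraph{The diffuse problem.} For $u(0)\in H^1(\Om)$, problem \eqref{CH} has a unique global solution. It is smooth for $t>0$, depends continuously on $u(0)$ in $H^1$, and satisfies (see, e.g., \cite{EZ,Tem})
\begin{equation}\label{energy}
M^\eps(u(t))+\int_s^t\|v\|_D^2=M^\eps(u(s)),\qquad M^\eps(u)=\int_\Om\frac\eps2|\nabla u|^2+\frac{W(u)}\eps .
\end{equation}

\paragraph{Layer potentials.} Let $G$ be the Green function of $-\Delta$ on $\T$ and let $\gamma_\pm(x)=(x,\pm h(x))$. For $V$ with zero mean put
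$$U_h[V](z)=-\sum_\pm\int G(z-\gamma_\pm(x'))V(x')\,dx',\qquad S_hV=-U_h[V]\circ\gamma_+ .$$
Then
\begin{equation}\label{weakU}
(U_h[V],\zeta)_D=-\int V(x)\,\zeta(x,h(x))\,dx\qquad\text{for all }\zeta\in H^1(\Om),
\end{equation}
and in particular $\int VS_hV=\|U_h[V]\|_D^2$. The next estimates do not deteriorate as $\min h\to0$.

\begin{lemma}\label{layer}
Let $h,k:\Sc\to[0,1]$ be $1$-Lipschitz with $H^2$ norms at most $N$, and let $V\in H^1(\Sc)$ have zero mean. With $C=C(N)$:
\begin{itemize}
\item[(i)] $\|V\|_{-1}+\|S_hV-\overline{S_hV}\|\le C\|U_h[V]\|_D$ and $\|U_h[V]\|_D\le C\|V\|$.
\item[(ii)] $\|\nabla U_h[V]\|_{\infty}\le C\|V\|_{H^1}$.
\item[(iii)] If $h>0$, the derivative of $S_h$ in a direction $\psi$ satisfies $\|\dot S_h[\psi]V\|_{H^1}\le C\|\psi\|_{H^1}\|V\|_{H^1}$. In all cases $\|(S_h-S_k)V\|_{H^1}\le C\|h-k\|_{H^1}\|V\|_{H^1}$.
\item[(iv)] If $h>0$ and $V$ are smooth, then $\|V'\|\le C\|(S_hV)''\|+C\|h'\|_{H^1}\|V\|_{H^1}$.
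\end{itemize}
\end{lemma}

\begin{proof}
Item (i) follows from \eqref{weakU} and the trace inequality.

After localization, and up to smooth kernels, $\nabla G$ is the Cauchy kernel. In complex notation let $\mathcal C_\pm g(z)=\int_\R g(x')(\gamma_\pm(x')-z)^{-1}dx'$, with $g$ compactly supported. By \cite{CMM}, the nontangential maximal function of $\mathcal C_\pm g$, taken from either side of the curve, is bounded in $L^2$ by $C\|g\|_{L^2}$. An integration by parts gives $(\mathcal C_\pm g)'=\mathcal C_\pm[(g/\gamma_\pm')']$, and $\|(g/\gamma'_\pm)'\|_{L^2}\le C\|g\|_{H^1}$. Hence the restriction of $\mathcal C_\pm g$ to any $1$-Lipschitz graph not meeting $\gamma_\pm$ has $H^1$ norm at most $C\|g\|_{H^1}$. Applied to vertical translates of $\gamma_\pm$, this gives (ii). For $h>0$ it also shows that the operators
$$K_\pm g(x)={\rm p.v.}\int\partial_2G(\gamma_+(x)-\gamma_\pm(x'))g(x')\,dx'$$
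are bounded on $H^1$ uniformly in $\min h$. For $K_+$ we use that the principal value is the mean of the two one-sided limits. Since
$$\dot S_h[\psi]V=\psi\,(K_++K_-)V+(K_--K_+)(\psi V),$$
the first part of (iii) follows. The second follows by integrating from $h+\delta$ to $k+\delta$ and letting $\delta\to0$.

For (iv), let $U=U_h[V]$ and integrate $\dv(|\nabla U|^2e_2-2\,\partial_yU\nabla U)=0$ over either of the two parts into which the graph divides $\Om$. Let $\tau$ be the unit tangent and $\nu$ the upward normal. Since $\partial_yU=0$ on the walls, in both cases
$$\int_{\gamma_+}\big((U_\tau^2-U_\nu^2)\nu_2-2U_\tau U_\nu\tau_2\big)d\HH^1=\int_{\rm wall}(\partial_xU)^2\ge0 .$$
Thus both normal derivatives are bounded in $L^2$ by the tangential one, and $\|V\|\le C\|(S_hV)'\|$. We apply this to $V'$, using (iii) and the identity $(S_hV)'=S_h(V')+\dot S_h[h']V$, which expresses translation invariance.
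\end{proof}

\section{Energies and preliminary results}\label{energies}

For $E\subset\Om$ let $m_E(x)$ be the length of its vertical section at $x$. If both phases meet almost every vertical segment in positive length, then $P(E)\ge2\pi$. So $P(E)<2\pi$ means that the layer is broken. A small perturbation cannot gain energy by breaking a layer of positive thickness.

\begin{lemma}\label{minimal}
There is $c_1>0$ with the following property. Let $k\in C^2(\Sc)$ satisfy $0<g\le k\le1$ and $|k'|\le1$. If $w=m_E-k$ has zero mean and $\|w\|_{L^1}\le c_1g^3$, then
$$P(E)\ge\LL(k)+\int\kappa(k)w+c_1\|w\|_\infty^2 .$$
\end{lemma}

\begin{proof}
Let $Z=\{m_E\in\{0,8\}\}$. The projections on $\Sc$ of $|D_x\chi_E|$ and $|D_y\chi_E|$ dominate $|Dm_E|$ and $\chi_{\Sc\setminus Z}\,dx$ respectively. Hence $P(E)\ge\LL(m_E)-|Z|$, with $\LL$ extended to $BV$ as usual. For $|q|\le1$ we have $\ell(r)-\ell(q)-\ell'(q)(r-q)\ge c(\ell(r-q)-1)$. Jensen's inequality and $\|w\|_\infty\le\min\{8,|Dw|(\Sc)\}$ then give
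$$\LL(m_E)\ge\LL(k)+\int\kappa(k)w+2c_1\|w\|_\infty^2$$
for some $c_1>0$. On $Z$ we have $|w|\ge g$. So if $|Z|>0$, then $|Z|\le c_1g^2\le c_1\|w\|_\infty^2$.
\end{proof}

We call $(\mu,E,p)$ a \emph{limit triple} in an open set $O$ if there are $\eps_i\to0$ and uniformly bounded smooth functions $u_i$ of bounded energy such that $u_i\to\chi_E$ in $L^1(O)$ and
$$p_i:=-\eps_i\Delta u_i+\frac{W'(u_i)}{\eps_i}\rightharpoonup p\ \text{ in }H^1(O),\qquad \mathsf e_i:=\frac{\eps_i}2|\nabla u_i|^2+\frac{W(u_i)}{\eps_i}\rightharpoonup\mu\ \text{ as measures}.$$
Dilating space by $1/\rho$ produces a limit triple with potential $\rho p$. The triple is \emph{admissible} if $O=\T$, the $u_i$ are even in $y$, and $\limsup\|p_i\|_D\le1$.

On $\T$ the uniform bound on $u_i$ is automatic. Indeed, testing the equation with $(u_i-1)_+^3$ gives $\|(u_i-1)_+\|_{L^4}\le C\eps_i\|p_i\|_{L^4}$. The local maximum principle on balls of radius $\eps_i$ then gives $u_i\le1+C\eps_i^{1/2}\|p_i\|_{L^4}$, and the lower bound is symmetric.

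The following is the planar case of the results of Tonegawa \cite{Ton1}, \cite[Theorem 1]{Ton2}.

\begin{theorem}\label{tonegawa}
For a limit triple, $\mu=\theta\HH^1\llcorner\Sigma$, where $\Sigma$ is a rectifiable set with unit tangent $\tau$ and $\theta$ is integer valued. Up to $\HH^1$-null sets, $\partial^*E$ is the set where $\theta$ is odd. Moreover $\eps_i\nabla u_i\otimes\nabla u_i\rightharpoonup(I-\tau\otimes\tau)\mu$.
\end{theorem}

The tensor $T_i=\mathsf e_iI-\eps_i\nabla u_i\otimes\nabla u_i$ satisfies $\dv T_i=p_i\nabla u_i$. Therefore
\begin{equation}\label{GT}
\int_O\tau\cdot(\nabla X\,\tau)\,d\mu=\int_E\dv(pX)\qquad\text{for all }X\in C_c^1(O;\R^2).
\end{equation}
We use this as a balance of forces across lines. Given a unit vector $n$ and a cut-off function $0\le\zeta\le1$, set
$$g(s)=\sum_{z\in\Sigma,\ z\cdot n=s}\zeta\,\theta\,|\tau\cdot n|,\qquad \Pi(s)=\int_{E\cap\{z\cdot n=s\}}\zeta p\,d\HH^1 .$$
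Take $X=f(z\cdot n)\zeta n$ in \eqref{GT}. By the coarea formula, for every open interval $J$,
\begin{equation}\label{slice}
|D(g-\Pi)|(J)\le\int_{\{z\cdot n\in J\}}|\nabla\zeta|\,d\mu+\int_{E\cap\{z\cdot n\in J\}}|\nabla(\zeta p)| .
\end{equation}
On $\T$ we may take $\zeta=1$ and $n=e_1$ or $e_2$. The coarea formula also shows that a bound $g\le\delta<1$, valid for a.e.\ $s\in J$, forces $|\tau\cdot n|\le\delta$ at $\mu$-a.e.\ point with $\zeta=1$ and $z\cdot n\in J$.

\begin{lemma}\label{local}
Let $Q_r=(-r,r)^2$ and let $(\mu_j,E_j,p_j)$ be limit triples in $Q_4$, even in $y$. Assume that $p_j$ is bounded in $H^1$, that $|E_j|\to0$, and that $\mu_j\rightharpoonup2\HH^1\llcorner\{y=0\}$. Then for large $j$ there are $h_j\ge0$, with $h_j\to0$ in $W^{1,\infty}(-1,1)$, such that in $Q_1$
\begin{equation}\label{graph}
E_j=F_{h_j},\qquad\mu_j=\HH^1\llcorner\{y=h_j\}+\HH^1\llcorner\{y=-h_j\}.
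\end{equation}
Moreover $\kappa(h_j)=p_j(x,h_j(x))$ on $\{h_j>0\}$.
\end{lemma}

\begin{proof}
Let $\zeta$ be supported in a small square away from the axis. The right-hand side of \eqref{slice} tends to zero. By the trace inequality on lines, $|\Pi_j|\le1/4$ if the square is small enough. Hence $g_j\le1/2$ for large $j$, both for $n=e_1$ and for $n=e_2$. So $\mu_j$ vanishes where $\zeta=1$. Since $|D\chi_{E_j}|\le\mu_j$ and $|E_j|\to0$, we conclude that in $Q_3$ both $\mu_j$ and $E_j$ are carried by a strip $\{|y|<\delta_j\}$, with $\delta_j\to0$. Testing \eqref{GT} with $y\zeta e_2$ now gives $\int_{Q_r}\tau_2^2\,d\mu_j\to0$ for $r<3$.

Fix $n$ with $n_1>0$. Let $J=(-2n_1,2n_1)$ and let $\zeta\in C_c^1(Q_3)$ equal $1$ on $Q_{5/2}$. For large $j$, the part of the strip where $z\cdot n\in J$ lies in $Q_{5/2}$. Thus the right-hand side of \eqref{slice} tends to zero, and $|\Pi_j|\le C(\delta_j/n_1)^{1/2}$ on $J$. Also $g_j\rightharpoonup2n_1$ on $J$, because $\mu_j$ converges and its tilt vanishes. Consequently
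\begin{equation}\label{gconv}
g_j\to2n_1\quad\text{in }L^\infty(J).
\end{equation}
For small $n_1$ this gives $|\tau\cdot n|\le3n_1$ at $\mu_j$-a.e.\ point of $Q_1$. As $n_1$ is arbitrary, $\tau_2\to0$ uniformly there.

Now \eqref{gconv} with $n=e_1$ shows that almost every vertical line meets $\Sigma_j$ with total multiplicity $2$. By symmetry it does so at two points $(x,\pm h_j(x))$, which may coincide. The parity statement in Theorem \ref{tonegawa} gives $E_j=F_{h_j}$. The measure $2|Dh_j|$ is dominated by the projection of $|\tau_2|\mu_j$, so $h_j$ is Lipschitz with constant $o(1)$. This proves \eqref{graph}. The last claim is \eqref{GT} for vertical fields vanishing near the axis.
\end{proof}

In the next statement the mean of $p$ is not assumed to be bounded uniformly in $a$. This matters, because arrays of small drops are equilibria with large potential.

\begin{prop}\label{structure}
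For every $K\ge1$ there is $a_K>0$ such that the following holds for $0<a<a_K$. Let $k\ge0$ satisfy $\|k'\|\le Ka$ and $a/K\le\bar k\le Ka$. Let $(\mu,E,p)$ be an admissible triple with
$$\mu(\T)\le4\pi+Ka^2,\qquad|E\triangle F_k|\le Ka^{4/3}.$$
Then $E=F_h$ and $\mu(\T)=2\LL(h)$, where $0\le h\le1/4$, $|h'|\le1/4$, and $\mu$ is the sum of the length measures of the graphs of $\pm h$. Moreover there is a measure $\lambda\ge0$, supported in $\{h=0\}$, such that
\begin{equation}\label{wall}
\kappa(h)=p(x,h(x))-\lambda\quad\text{in }\mathcal D'(\Sc).
\end{equation}
\end{prop}

\begin{proof}
Consider any sequence of such triples with $a_j\to0$. It suffices to prove the conclusion along a subsequence. We may assume that $k_j/a_j\to k$ uniformly, with $k\ge k_0>0$ on an interval $I$. Since $|E_j|\le Ca_j$,
\begin{equation}\label{small}
\int_{E_j}|p_j-\bar p_j|+|\nabla p_j|\to0 .
\end{equation}

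\textbf{The product $a_j\bar p_j$ tends to zero.} Use \eqref{slice} with $\zeta=1$ and $n=e_2$. Since $\mu_j(\T)<15$, the horizontal lines which miss $\Sigma_j$ fill a set of heights of measure at least $1$. Almost all of them lie in a single phase, and most of them lie outside $E_j$. On these $g_j=\Pi_j=0$. Hence $g_j-\Pi_j\to0$ uniformly, and integration gives
\begin{equation}\label{virial}
\int_\T\tau_2^2\,d\mu_j=\bar p_j|E_j|+o(1).
\end{equation}
So $a_j\bar p_j$ is bounded. Suppose that it tends to $c\ne0$. Over $I$ there are of the order of $1/a_j$ disjoint squares of side $k_0a_j$ centered on the graph of $k_j$. In one of them $\mu_j$ has mass $O(a_j)$ and $E_j\triangle F_{k_j}$ has area $o(a_j^2)$. Dilate this square by $1/a_j$. The rescaled potentials tend to $c$ in $H^1$, and so do those of a suitable diagonal sequence of phase fields. We obtain a limit triple with $E=\{y<0\}$ and $p=c$. By \eqref{GT}, the corresponding integral varifold has bounded first variation, and curvature of modulus $|c|/\theta$ on the line $\{y=0\}$. But two integral $1$-varifolds with locally bounded first variation have the same curvature almost everywhere on their intersection \cite{LM}. Comparing with the line itself gives a contradiction.

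\textbf{The measures converge to the double axis.} By \eqref{virial} the tilt tends to zero, and $\int_{E_j}|p_j|\to0$. Thus \eqref{slice} with $n=e_1$ shows that the projection of $\mu_j$ on $\Sc$ differs from a constant $c_j\le2+o(1)$ by $o(1)$ in total variation. By \eqref{GT} with horizontal fields, every limit $\mu$ of $\mu_j$ is invariant under translations in $x$. For $x\in I$ outside a set of measure $o(1)$, the section of $E_j$ has a jump in each of the intervals $(0,2k_j)$ and $(-2k_j,0)$. So $\mu\ge2\HH^1$ on $I\times\{0\}$. It follows that $\mu=2\HH^1\llcorner\{y=0\}$.

\textbf{The means $\bar p_j$ are bounded.} Suppose $|\bar p_j|\to\infty$, and put $\rho_j=(a_j/|\bar p_j|)^{1/2}$. Then $\rho_j$, $a_j/\rho_j$ and $\rho_j\bar p_j$ all tend to zero. By averaging we find intervals $I_j\subset I$ of length $8\rho_j$, with centers $x_j\to x_\infty$, over which $\mu_j$ has mass at most $(2+o(1))|I_j|$, the set $E_j\triangle F_{k_j}$ has area $o(a_j\rho_j)$, and
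$$\int_{I_j}\sup_y|p_j-\bar p_j|^2\,dx\le C\rho_j .$$
Dilate by $1/\rho_j$ about $(x_j,0)$. Counting jumps as above, we see that the rescaled measures converge to the double axis, so Lemma \ref{local} applies. Let $h_j$ be the resulting height in the original variables, and let $f_j(x)=h_j(x_j+\rho_jx)/a_j$. Then $f_j\to k(x_\infty)>0$ in $L^1(-1,1)$, while on $\{f_j>0\}$
$$f_j''=-\ell(h_j')^3\,p_j/|\bar p_j|=\mp1+o(1)\quad\text{in }L^2 .$$
Choose $x'\in(-1/2,1/2)$ with $f_j(x')\to k(x_\infty)$. Starting from $x'$, move in a direction in which the derivative of $f_j$ at $x'$ is nonnegative. The bound on $f_j''$ keeps $f_j$ positive on an interval of fixed length. Passing to the limit in distributions on that interval gives $0=\mp1$, a contradiction.

Now Lemma \ref{local} applies around every point of the axis. The first paragraph of its proof shows that $\mu_j$ and $E_j$ vanish away from the axis. This proves all the claims for large $j$, except for the sign of $\lambda$.

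\textbf{The sign of $\lambda$.} We drop $j$, define $\lambda$ by \eqref{wall}, and let $u_i$ generate the triple. Test $\dv T_i=p_i\nabla u_i$ on $\{y>0\}$ with $\varphi(x)\zeta(y)e_2$, where $\zeta=1$ on $[0,1]$ and $\zeta=0$ for $y\ge2$. On the axis $\partial_yu_i=0$, so $(T_i)_{22}=\mathsf e_i$ there. The limit of $\eps_i|\partial_xu_i\,\partial_yu_i|$ is dominated by $|\tau_2|\mu$, which does not charge the axis. We obtain
\begin{equation}\label{trace}
\lim_i\int\varphi\,\big(\mathsf e_i+p_i(1-u_i)\big)(x,0)\,dx=\int\varphi\,p(x,h)-\int\varphi'\ell'(h')=\langle\lambda,\varphi\rangle .
\end{equation}
Thus $\mathsf e_i(\cdot,0)$ is bounded in $L^1(\Sc)$, and a subsequence converges to a measure $\lambda_0\ge0$ which differs from $\lambda$ by an $L^2$ function. The atoms of $\lambda_0$ are therefore jumps of $\ell'(h')$, and have mass at most $1/2$.

By the one-dimensional Modica--Mortola estimate, a subsequence of $u_i(\cdot,0)$ converges to a $\{0,1\}$-valued function, each jump of which produces an atom of $\lambda_0$ of mass at least $1$. So this function is constant. Near a point of the axis where $h>0$ we have $\mu=0$ and $\chi_E=1$. There $\int_0^{u_i}\sqrt{2W}\to1$ in $W^{1,1}$, and the traces converge. Hence the constant is $1$, and \eqref{trace} gives $\lambda=\lambda_0\ge0$.
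\end{proof}

\section{Existence of the smooth gradient flow up to contact}\label{smooth}

Fix $\phi\in C^\infty(\Sc)$ with zero mean, $\phi\ne0$, and let $b_0=-a\min\phi>0$. In this section constants depend only on $\phi$, and $a$ is small. For a positive graph, the Mullins--Sekerka flow reads $\partial_t\chi_{F_h}=\Delta v$ with $v=\kappa(h)$ on the graph. Equivalently,
\begin{equation}\label{MS}
S_hh_t=-\kappa(h)+{\rm const},\qquad h(0)=b+a\phi,\qquad b_0<b\le1/2 .
\end{equation}
The mean $\bar h=b$ is conserved. By the classical local theory (\cite{CHY,ES}; see \cite[Section 3]{AFJM} for the periodic setting), there is a unique smooth positive solution $h^b$ on a maximal interval $[0,t(b))$. It can be continued as long as it stays in a compact set of positive functions in $C^{2,\alpha}$, for a fixed $\alpha\in(0,1)$.

\begin{prop}\label{apriori}
On $[0,t(b))$ the solution $h=h^b$ satisfies, with $\kappa=\kappa(h)$,
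\begin{gather}
\|h-b\|_{H^2}\le Cae^{-ct},\qquad\|h_t\|_{H^1}+\|\kappa\|_{W^{1,\infty}}\le Ca,\label{est1}\\
\int_0^{t(b)}\big(\|\kappa_t\|^2+\|h_{tx}\|_\infty^2+\|h_{tt}\|_{-1}^2\big)dt\le Ca^2.\label{est2}
\end{gather}
There is $T_0$, independent of $a$ and $b$, such that either $t(b)=\infty$ or $t(b)\le T_0$. In the second case $h$ and $h_t$ converge as $t\uparrow t(b)$, in $C^2$ and weakly in $H^1$ respectively. The limits satisfy \eqref{MS} and $\min h(t(b))=0$.
\end{prop}

\begin{proof}
Let $V=h_t$ and
$$Y=\int VS_hV,\qquad Z=\int\ell''(h')(V')^2,\qquad X=\int V_tS_hV_t .$$
By Lemma \ref{layer}(i) and (iv), $Y(0)+Z(0)\le Ca^2$. We argue on the maximal interval on which $\|h-b\|_{H^2}$ and $Y$ are smaller than a fixed small constant. There $\|h''\|^2\le CY\le CZ$. Differentiating \eqref{MS} gives
\begin{equation}\label{diff}
S_hV_t=(\ell''(h')V')'-\dot S_h[V]V+{\rm const},\qquad\|\dot S_h[V]V\|_{H^1}\le CZ .
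\end{equation}
Hence
$$\frac{dY}{dt}=-2Z-\int V\dot S_h[V]V\le-2Z+CY^{1/2}Z\le-Z\le-cY .$$
So $Y\le Ca^2e^{-ct}$ and $\int Z\,dt\le Ca^2$. For small $a$ the interval is therefore all of $[0,t(b))$.

Since $V'$ vanishes somewhere, \eqref{diff} and Lemma \ref{layer}(i) give
$$\|V'\|_\infty\le C\|(\ell''(h')V')'\|=C\|\kappa_t\|\le C(X^{1/2}+Z).$$
Testing \eqref{diff} with $V_t$ yields
$$X+\frac12\frac{dZ}{dt}\le C\|V'\|_\infty Z+CX^{1/2}Z\le\frac12X+CZ^2 .$$
Gronwall's lemma gives $Z+\int X\,dt\le Ca^2$. Together with Lemma \ref{layer}(ii), this proves \eqref{est1} and \eqref{est2}.

If $t(b)<\infty$, the convergence follows from these bounds, and the equation passes to the limit by Lemma \ref{layer}(iii). As $h$ is bounded in $W^{3,\infty}$, the only obstruction to continuation is $\min h\to0$. Since $b\ge ca$, the first bound in \eqref{est1} excludes this after a time $T_0$.
\end{proof}

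For $h=0$, the operator $S_h$ is the Fourier multiplier $\coth(8|n|)/|n|$. The linearized solution is thus
$$\eta(x,t)=\sum_{n\ne0}\hat\phi_n\,e^{-t|n|^3\tanh(8|n|)}e^{inx}.$$
From now on we assume that it violates the minimum principle:
\begin{equation}\label{over}
\inf_{x\in\Sc,\ t>0}\eta(x,t)<\min\phi .
\end{equation}
This is an open condition. It holds for $\phi=-\cos x+\frac15\cos2x$, whose minimum is at $x=0$, where $\eta_t(0,0)=\tanh8-\frac85\tanh16<0$.

We call $b$ \emph{transversal} if $t(b)<\infty$ and $h^b_t(x,t(b))<0$ at every zero $x$ of $h^b(\cdot,t(b))$.

\begin{prop}\label{threshold}
There is $b^*\in(b_0,Ca]$ such that $t(b)=\infty$ for $b>b^*$, and $t(b)\le t_*:=t(b^*)<\infty$ for $b\le b^*$. Almost every $b\in(b_0,b^*)$ is transversal.
\end{prop}

\begin{proof}
Let $b'<b$, $\beta=b-b'$, $h=h^{b'}$, $k=h^b$ and $w=k-h$. The quantity $R=\int\ell(k')-\ell(h')-\ell'(h')w'$ is comparable with $\|w'\|^2$, and $R(0)=0$. We have
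$$\frac{dR}{dt}=\int(\kappa(k)-\kappa(h))w_t+\int\big(\ell'(k')-\ell'(h')-\ell''(h')w'\big)h_{tx}.$$
By \eqref{MS} and Lemma \ref{layer}, the first term equals
$$-\int w_tS_kw_t-\int w_t(S_k-S_h)h_t\le Ca^2\|w\|_{H^1}^2\le Ca^2(R+\beta^2).$$
The second is at most $C\|h_{tx}\|_\infty R$. So $\|w'\|\le Ca\beta$ for $t\le T_0$. For small $a$ this gives
\begin{equation}\label{order}
\tfrac12(b-b')\le h^b-h^{b'}\le\tfrac32(b-b')\qquad\text{for }t\le\min\{T_0,t(b),t(b')\}.
\end{equation}
In particular $t(\cdot)$ is nondecreasing. By \eqref{est1}, $t(b)=\infty$ for $b>Ca$.

Fix $\sigma$ with $-\min\phi<\sigma<-\inf\eta$. We claim that $t(\sigma a)<\infty$ for small $a$. Otherwise, along a sequence $a\to0$, the functions $(h^{\sigma a}-\sigma a)/a$ would converge locally uniformly to $\eta$, by \eqref{est1} and Lemma \ref{layer}(iii). This would give $\sigma+\eta\ge0$, which is false. So $b^*=\sup\{b:t(b)<\infty\}$ lies in $(b_0,Ca]$. If $t(b^*)$ were infinite, $h^{b^*}$ would have a positive minimum on $[0,T_0]$. By \eqref{order}, slightly smaller $b$ would then have $t(b)=\infty$, contrary to the definition of $b^*$.

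Finally, the monotone function $t(\cdot)$ has a finite derivative at almost every $b<b^*$. For such $b$, and for $b'<b$ close to it, \eqref{order} gives
$$h^b(x,t(b'))\ge\tfrac12(b-b')\ge c_b\,(t(b)-t(b')),\qquad c_b>0 .$$
In particular $t(b')<t(b)$. Letting $b'\uparrow b$ at a zero $x$ of $h^b(\cdot,t(b))$ gives $h^b_t(x,t(b))\le-c_b$.
\end{proof}

\section{The sharp interface limit}\label{sharp}

\subsection{Hypotheses}

Our hypotheses concern only the initial data.
\begin{itemize}
\item[(H1)] The function $\phi\in C^\infty(\Sc)$ has zero mean and satisfies \eqref{over}.
\item[(H2)] The number $a>0$ is fixed, and is smaller than a constant depending only on $\phi$.
\end{itemize}
Let $q(s)=(1+e^{-6s})^{-1}$ be the optimal profile. For $b\in(b_0,2b^*]$ let $u^{\eps,b}$ solve \eqref{CH} with
\begin{equation}\label{data}
u^{\eps,b}(x,y,0)=q\Big(\frac{b+a\phi(x)-y}{\eps\,\ell(a\phi'(x))}\Big).
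\end{equation}
These data depend continuously on $b$ in $H^1$. They are well prepared: if $\eps_j\to0$ and $b_j\to b>b_0$, they converge to $\chi_{F_{b+a\phi}}$, and their energies converge to $\LL(a\phi)$. Fix $K_0=K_0(\phi)$ such that $\LL(a\phi)\le2\pi+(K_0-1)a^2$. We may assume $K_0a^2<1$.

Write $u_j=u^{\eps_j,b_j}$, with potential $v_j$. By \cite{Chen96} and Helly's theorem, a subsequence satisfies
\begin{gather*}
u_j\to\chi_E\ \text{ in }C_{\rm loc}([0,\infty);L^1(\Om)),\qquad\nabla v_j\rightharpoonup\nabla v\ \text{ in }L^2(\Om\times(0,\infty)),\\
M^{\eps_j}(u_j(t))\to\E(t)\quad\text{for every }t\ge0 .
\end{gather*}
We call $(E,v,\E)$ a \emph{limit solution with thickness $b$}. The function $\E$ is nonincreasing, $P(E(t))\le\E(t)$, and
\begin{equation}\label{mass}
\frac d{dt}\int_{E(t)\cap\Om}\zeta=-(v,\zeta)_D\qquad\text{for all }\zeta\in H^1(\Om).
\end{equation}
Its \emph{rupture time} is $T_r=\sup\{t:\E(t)\ge2\pi-a^2\}$.

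A time $t>0$ is \emph{calm} if $\liminf_j\|v_j(t)\|_D\le1$. Consider a subsequence along which $\|v_j(t)\|_D$ has a limit at most $1$. The means of $v_j(t)$ are then bounded, as one sees by testing $\dv T_j=v_j\nabla u_j$ with a fixed field $X$ such that $\int_{E(t)}\dv X\ne0$. So a further subsequence generates an admissible triple $(\mu,E(t),p)$ with $\mu(\T)=2\E(t)$. We call any such $p$ a \emph{potential at time $t$}. By \eqref{energy} and Fatou's lemma,
\begin{equation}\label{calm}
\big|\{t\in(0,T_r):t\text{ is not calm}\}\big|\le K_0a^2 .
\end{equation}

\subsection{Convergence of gradient flows}

We fix a limit solution with thickness $b$.

\begin{prop}\label{film}
At every calm time $t<T_r$ we have $E(t)=F_h$ and $\E(t)=\LL(h)$, where $h=m_{E(t)}$. The conclusions of Proposition \ref{structure} hold for every potential at time $t$.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the compact set of $1$-Lipschitz functions $k\ge0$ with $\bar k=b$ and $\LL(k)\le\E(0)$. They satisfy $\|k'\|\le Ca$. Define the continuous function
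$$f(t)=\min_{k\in\mathcal K}\ \sup\Big\{\int_\Om(\chi_{E(t)}-\chi_{F_k})\zeta:\ \|\zeta\|_D\le1\Big\},\qquad f(0)=0 .$$
Suppose $f(t)\le2K_0a^2$, and let $k$ attain the minimum. Test with the truncation of $(y-k)/r$ at $\pm1$. This gives $|E(t)\triangle F_k|\le Cr+Ca^2r^{-1/2}$, which is $Ca^{4/3}$ for $r=a^{4/3}$. If in addition $t$ is calm, Proposition \ref{structure} applies, and hence $f(t)=0$.

It remains to prove $f\le K_0a^2$ on $[0,T_r)$. Otherwise there are $s<t<T_r$ with $f(s)=0$, $f(t)>K_0a^2$ and $0<f\le2K_0a^2$ on $(s,t]$. No time in $(s,t]$ is calm, so $\int_s^t(1-\|v_j\|_D)_+\to0$. Since $d\le d^2+(1-d)_+$ for $d\ge0$, we get
$$f(t)\le\liminf_j\int_s^t\|v_j\|_D\le\lim_j\int_s^t\|v_j\|_D^2=\E(s)-\E(t)\le K_0a^2,$$
a contradiction.
\end{proof}

The next lemma reduces energy estimates to computations at calm times. For $\zeta\in H^1(\Om)$ put
$$Q_\zeta(p)=-\|p\|_D^2+(p,\zeta)_D+\tfrac14\|p-\zeta\|_D^2 .$$

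\begin{lemma}\label{fatou}
Let $\zeta:(s,t)\to H^1(\Om)$ be measurable with $\|\zeta\|_D\le1/4$. Let $\Phi\in L^1(s,t)$ satisfy $\Phi\ge-1/2$. Assume that $\Phi(r)\ge Q_{\zeta(r)}(p)$ for almost every calm $r$ and every potential $p$ at time $r$. Then
$$\E(t)-\E(s)+\int_s^t(v,\zeta)_D+\frac14\int_s^t\|v-\zeta\|_D^2\le\int_s^t\Phi .$$
The choice $\Phi=1$ is always allowed.
\end{lemma}

\begin{proof}
By \eqref{energy} and lower semicontinuity, the left-hand side is at most $\limsup_j\int_s^tQ_\zeta(v_j)$. With $d=\|p\|_D$ we have $Q_\zeta(p)\le-\frac34d^2+\frac18d+\frac1{64}$. This is always less than $1$, and it is less than $-1/2$ for $d\ge1$. Moreover $Q_\zeta$ is weakly upper semicontinuous. Hence $\limsup_jQ_{\zeta(r)}(v_j(r))\le\Phi(r)$ for almost every $r$, and Fatou's lemma applies.
\end{proof}

\begin{prop}\label{before}
For $0\le t<t(b)$ we have $E(t)=F_{h^b(t)}$ and $\E(t)=\LL(h^b(t))$.
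\end{prop}

\begin{proof}
Fix $T<t(b)$. Write $k=h^b$, $V=k_t$, $\kappa=\kappa(k)$, $w=m_E-k$, and
$$\RE(t)=\E(t)-\LL(k)-\int\kappa w .$$
Let $g=\min_{\Sc\times[0,T]}k>0$. Let $[0,T']$ be the largest subinterval of $[0,T]$ starting at $0$ on which $\|w\|_{L^1}\le\delta$, where $\delta=\delta(a,g)$ is small. On it Lemma \ref{minimal} gives $\RE\ge c_1\|w\|_\infty^2$, and therefore $\E>2\pi-a^2$. So $T'\le T_r$.

At a calm time $t<T'$, the function $h=m_{E(t)}$ is $1$-Lipschitz, so $h\ge g/2$ if $\delta$ is small. Thus $\lambda=0$, and $\kappa(h)=p(x,h)$ for every potential $p$. Since $\kappa(h)$ has zero mean, $\|h\|_{H^2}$ is bounded by an absolute constant. Also $\RE\ge c\|w\|_{H^1}^2$. Set
$$U=U_h[V],\qquad r(x)=U(x,h(x))-\kappa(x),\qquad\zeta=U-r .$$
Up to a constant, $r=(S_k-S_h)V$, so $\|r\|_D\le Ca\|w\|_{H^1}$ by Lemma \ref{layer}(iii). At the other times set $\zeta=\kappa$. In both cases $\|\zeta\|_D\le Ca\le1/4$.

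We claim that $(v,\zeta)_D=(v,\kappa)_D$ for almost every $t<T'$. Almost every calm time $t$ is a Lebesgue point of $\nabla v$ and a limit of other calm times $t'$. The graphs at the times $t'$ converge uniformly to the graph at time $t$. So \eqref{mass} gives $(v(t),\psi)_D=0$ whenever $\psi$ vanishes near this graph. The function $\zeta-\kappa$ is continuous and vanishes on the graph, and the claim follows by truncation. Using \eqref{mass} once more, we get
\begin{equation}\label{Rid}
\RE(t)=\E(t)-\E(0)+\int_0^t(v,\zeta)_D-\int_0^t\!\!\int\kappa_tw .
\end{equation}

Let $p$ be a potential at a calm time. By \eqref{weakU},
$$-\|p\|_D^2+(p,\zeta)_D=-\|p-U\|_D^2-(p-U,r)_D+\int V(\kappa(h)-\kappa).$$
Since $\frac14\|p-\zeta\|_D^2\le\frac12\|p-U\|_D^2+\frac12\|r\|_D^2$, it follows that
\begin{align*}
Q_\zeta(p)-\int\kappa_tw&\le\|r\|_D^2+\int V'\big(\ell'(h')-\ell'(k')-\ell''(k')w'\big)\\
&\le C(1+\|V'\|_\infty)\RE .
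\end{align*}
At every time, moreover, $|\int\kappa_tw|\le\frac12+C\|\kappa_t\|^2\RE$. So Lemma \ref{fatou} applies with
$$\Phi=\int\kappa_tw+\omega\RE,\qquad\omega=C(1+\|V'\|_\infty+\|\kappa_t\|^2)\in L^1(0,T).$$
By \eqref{Rid}, $\RE(t)\le\int_0^t\omega\RE$. Hence $\RE=0$ and $w=0$ on $[0,T']$, and so $T'=T$. Finally $E(t)=F_{k(t)}$ at calm times by Proposition \ref{film}. These have full measure in $(0,T)$: indeed $\E=\LL(k)$ there, so that $|\E'|\le Ca^2<1$ by \eqref{est1}, while $-\E'\ge\liminf_j\|v_j\|_D^2$ almost everywhere by \eqref{energy} and Fatou's lemma. The conclusion for all $t$ follows by continuity.
\end{proof}

\begin{prop}\label{rupture}
If $b$ is transversal, then $T_r\le t(b)+K_0a^2$.
\end{prop}

\begin{proof}
Shift time so that the contact occurs at $t=0$. Let $h_0$ and $V_0$ be the limits of $h^b$ and $h^b_t$ at that time, and let $\kappa_0=\kappa(h_0)$. Add a constant to $U_{h_0}[V_0]$ to obtain a function $v_0$ with $v_0(x,h_0)=\kappa_0$. By Lemma \ref{layer}(ii), $\|\nabla v_0\|_\infty\le Ca$. Put
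$$\RE(t)=\E(t)-\LL(h_0)-\int_\Om(\chi_{E(t)}-\chi_{F_{h_0}})v_0 .$$
Proposition \ref{before} gives $E(0)=F_{h_0}$ and $\RE(0)\le0$. By \eqref{mass},
$$\RE(t)-\RE(s)=\E(t)-\E(s)+\int_s^t(v,v_0)_D ,$$
so we can estimate $\RE$ by Lemma \ref{fatou} with $\zeta=v_0$. At a calm time $t\in(0,T_r)$ let $E(t)=F_h$ and $w=h-h_0$. The last term in $\RE$ differs from $\int\kappa_0w$ by at most $Ca\|w\|^2$. Since $w$ has zero mean and $a$ is small,
\begin{equation}\label{coer}
\RE(t)\ge c\|w\|_{H^1}^2 .
\end{equation}
By \eqref{calm}, it suffices to show that $(0,T_r)$ contains no calm time. Suppose it does, and let $t_1$ be the infimum of these times.

If $t_1>0$, apply Lemma \ref{fatou} with $\Phi=-1/2$ before $t_1$ and $\Phi=1$ afterwards. This gives $\RE(t)\le-t_1/2+(t-t_1)$ for $t\ge t_1$, which contradicts \eqref{coer} at calm times close to $t_1$.

So $t_1=0$. At small calm times $h$ is uniformly close to $h_0$. By transversality its zeros then lie in $\{V_0<0\}$, and hence $\int V_0\,d\lambda\le0$. Let $p$ be a potential at such a time. By \eqref{weakU},
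$$Q_{v_0}(p)=-\tfrac34\|p-v_0\|_D^2+\int V_0\,(p-v_0)(x,h_0).$$
Moving the trace from $h_0$ to $h$ changes the last integral by at most $C\|w\|_{L^1}^{1/2}\|p-v_0\|_D$. Also $|v_0(x,h)-\kappa_0|\le C|w|$. Thus, by \eqref{wall} and \eqref{coer},
$$Q_{v_0}(p)\le C\|w\|_{L^1}+\int V_0'\big(\ell'(h')-\ell'(h_0')\big)+\int V_0\,d\lambda\le C\sqrt{\RE}.$$
For small $t$, Lemma \ref{fatou} now gives
$$\RE(t)+\frac14\int_0^t\|v-v_0\|_D^2\le C\int_0^t\sqrt{\RE_+}.$$
Therefore $\RE(t)\le Ct^2$. Along calm times $t\downarrow0$, \eqref{coer} yields
$$\|w(t)\|_{H^1}\le Ct,\qquad\int_0^t\|v-v_0\|_D^2\le Ct^2 .$$
For $\varphi\in C^1(\Sc)$, \eqref{mass} and \eqref{weakU} give
$$\int w(t)\varphi=-\int_0^t(v,\varphi)_D=t\int V_0\varphi+O(t^{3/2}).$$
So $w(t)/t\to V_0$ weakly in $H^1$, and hence uniformly. At a zero $x_0$ of $h_0$ we have $w(x_0,t)=h(x_0,t)\ge0$, whereas $V_0(x_0)<0$. This is a contradiction.
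\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{main}
Assume (H1) and (H2), and let $b^*$ and $t_*$ be as in Proposition \ref{threshold}. All limit solutions with thickness $b^*$ start from the smooth embedded interface $\{y=b^*+a\phi\}$, and coincide with the smooth Mullins--Sekerka flow on $[0,t_*)$. Among them are the following.
\begin{itemize}
\item[(i)] A solution which heals: $E(t)=F_{h(t)}$ for all $t$, with $\|h(t)-b^*\|_{H^2}\le Cae^{-ct}$.
\item[(ii)] For each $T\ge t_*+1$, a solution which breaks with delay: $\E(t)>2\pi$ for $t\le T-1$, and $P(E(t))\le2\pi-a^2/2$ for all $t\ge T$.
\item[(iii)] For each sufficiently large $T$, a continuum of solutions whose sets $E(T)$ are pairwise different.
\item[(iv)] A solution which stays singular. For all $t>0$ outside a set of finite measure, $E(t)=F_h$ and $\E(t)=P(E(t))$, and the zero set of $h$ is finite and nonempty. At each zero, the boundary of $E(t)$ in $\T$ consists of two $C^1$ arcs crossing transversally.
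\end{itemize}
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{before}. Choose $b_n^+\downarrow b^*$ and transversal values $b_n^-\uparrow b^*$. By Proposition \ref{before}, as $\eps\to0$ the whole family $u^{\eps,b_n^+}$ converges to the global smooth flow, together with its energy. By Proposition \ref{rupture}, every limit solution with thickness $b_n^-$ has $T_r<t_*+1$. So for fixed $n$ and $T\ge t_*+1$,
\begin{equation}\label{two}
\lim_{\eps\to0}M^\eps\big(u^{\eps,b_n^+}(T)\big)\ge2\pi,\qquad\limsup_{\eps\to0}M^\eps\big(u^{\eps,b_n^-}(T)\big)\le2\pi-a^2 .
\end{equation}

\textbf{Proof of (i).} By \eqref{est1}, a subsequence of $h^{b_n^+}$ converges locally uniformly to a function $h$ with the stated decay. Take $\eps_n\to0$ fast enough. We denote the resulting limit solution by $E^+$.

\textbf{Proof of (ii).} By \eqref{two} and continuity in $b$, there are $\eps_n\to0$ and $b_n\in(b_n^-,b_n^+)$ with $M^{\eps_n}(u^{\eps_n,b_n}(T))=2\pi-a^2/2$. A subsequence gives a limit solution with thickness $b^*$ and $\E(T)=2\pi-a^2/2$. In particular $T\le T_r$, and the bound on the perimeter follows. We claim that
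\begin{equation}\label{gamma}
\E(T-1)\ge2\pi+\gamma,\qquad\text{with $\gamma>0$ independent of $T$.}
\end{equation}
Let $\delta=c_1(b^*)^3$, and apply Lemma \ref{minimal} with $k=b^*$. It shows that $P(E)\ge2\pi$ when $\|m_E-b^*\|_{L^1}\le\delta$, and that $P(E)\ge2\pi+c_1(\delta/2\pi)^2$ when equality holds. Choose $\gamma\le c_1(\delta/2\pi)^2$ so small that every $1$-Lipschitz $h$ with mean $b^*$ and $\LL(h)<2\pi+\gamma$ satisfies $\|h-b^*\|_{L^1}<\delta$.

By \eqref{calm} there is a calm time $s\in(T-1,T)$. If \eqref{gamma} fails, Proposition \ref{film} gives $\|m_{E(s)}-b^*\|_{L^1}<\delta$. This distance is continuous in time, and it cannot reach $\delta$ later because $\E<2\pi+\gamma$. Hence $\E(T)\ge2\pi$, a contradiction.

\textbf{Proof of (iii).} For large $T$ the layer $E^+(T)$ has positive thickness, so $P(E^+(T))\ge2\pi$. By lower semicontinuity, every set of perimeter at most $2\pi-a^2$ has $L^1$ distance at least some $d>0$ from $E^+(T)$. Fix $r\in(0,d)$. For $n$ large along the subsequence of (i), and $\eps$ small depending on $n$, the continuous function
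$$b\mapsto\|u^{\eps,b}(T)-\chi_{E^+(T)}\|_{L^1(\Om)}$$
is smaller than $r$ at $b_n^+$ and larger than $r$ at $b_n^-$. Choosing $b_n$ where it equals $r$, we obtain a limit solution with thickness $b^*$ for which $E(T)$ has distance exactly $r$ from $E^+(T)$.

\textbf{Proof of (iv).} By \eqref{gamma} with $T=n$, we can choose $\eps_n\to0$ and $b_n\to b^*$ such that $M^{\eps_n}(u^{\eps_n,b_n}(n-1))\ge2\pi+\gamma/2$. The resulting limit solution has $\E\ge2\pi+\gamma/2$ at all times, so $T_r=\infty$.

Let $d\in(0,1)$ be small in terms of $\gamma$ and $b^*$. By \eqref{energy} and Fatou's lemma, the set of times with $\liminf_j\|v_j(t)\|_D>d$ has measure at most $\E(0)/d^2$. Fix $t>0$ outside this set. Then $t$ is calm, $E(t)=F_h$, and there is a potential $p$ with $\|p\|_D\le d$. The trace $f(x)=p(x,h(x))$ satisfies $\|f-\bar f\|\le Cd$. Since $\lambda$ is supported in $\{h=0\}$, testing \eqref{wall} with $h$ gives
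$$\int fh=\int h'\ell'(h')\ge\LL(h)-2\pi\ge\gamma/2 .$$
Thus $\bar f\ge c_2>0$, with $c_2$ independent of $t$ and of small $d$. Testing with $1$ gives $\lambda(\Sc)=2\pi\bar f>0$, so $h$ has zeros.

Let $(x_1,x_2)$ be a component of $\{h>0\}$ which contains a maximum point of $h$. Its length is at least $2b^*$. Hence
$$\ell'(h'(x_1^+))-\ell'(h'(x_2^-))=\int_{x_1}^{x_2}f\ge2b^*c_2-Cd\ge b^*c_2 ,$$
and $|h'|\ge b^*c_2/2$ at one of its ends.

Next use \eqref{slice} with $\zeta=1$ and $n=e_1$. It shows that
$$x\mapsto\frac{2}{\ell(h'(x))}-\int_{-h(x)}^{h(x)}p(x,y)\,dy$$
is absolutely continuous, with variation at most $Cd$. The integral is continuous in $x$ and vanishes at the zeros of $h$. So $|h'|$ has a continuous representative, and the values of $1/\ell(h')$ at any two zeros differ by at most $Cd$. For small $d$ it follows that $|h'|\ne0$ at every zero.

Since $h$ is $C^1$ on $\{h>0\}$, the function $|h'|$ vanishes somewhere between any two zeros of $h$. So the zeros are isolated, and at each of them $h$ has opposite nonzero one-sided derivatives. There the graphs of $\pm h$ form two $C^1$ arcs crossing transversally. Finally $P(E(t))=\LL(h)=\E(t)$, because $h$ has finitely many zeros.
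\end{proof}

\begin{remark}
At the times described in (iv) the limit has multiplicity one, so the loss of regularity is not caused by hidden boundaries. Seen in $\Om$, the interface meets the wall in a V shape rather than orthogonally. By adding variables on which the solutions do not depend, the theorem extends to $\Om\times(0,1)^{N-2}$ for every $N\ge3$. If $\phi$ is even, as in our explicit example, it also holds in the rectangle $(0,\pi)\times(0,8)$ with Neumann conditions.
\end{remark}

\begin{remark}\label{flat}
The solution in (iv) is not a limit of the minimizing movements scheme of \cite{LS} on $\T$. At almost every time, such a limit is approximated by regular sets of bounded perimeter whose curvatures are traces of functions bounded in $H^1$ \cite{Rog}. By the trace estimate in \cite[Lemma 2.1]{Sch}, these curvatures are bounded in $L^2$. So the boundaries consist of a bounded number of disjoint embedded closed curves, and a subsequence of them converges in $C^1$. The limit curves cover the limit interface and cannot cross transversally, since the approximating curves would then intersect. This is incompatible with (iv).
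\end{remark}

\begin{thebibliography}{99}

\bibitem{AFJM} E. Acerbi, N. Fusco, V. Julin, M. Morini, Nonlinear stability results for the modified Mullins--Sekerka and the surface diffusion flow, J. Differential Geom. 113 (2019).

\bibitem{ABC} N. D. Alikakos, P. W. Bates, X. Chen, Convergence of the Cahn--Hilliard equation to the Hele-Shaw model, Arch. Rational Mech. Anal. 128 (1994).

\bibitem{Chen93} X. Chen, The Hele-Shaw problem and area-preserving curve-shortening motions, Arch. Rational Mech. Anal. 123 (1993).

\bibitem{Chen96} X. Chen, Global asymptotic limit of solutions of the Cahn--Hilliard equation, J. Differential Geom. 44 (1996).

\bibitem{CHY} X. Chen, J. Hong, F. Yi, Existence, uniqueness, and regularity of classical solutions of the Mullins--Sekerka problem, Comm. Partial Differential Equations 21 (1996).

\bibitem{CMM} R. R. Coifman, A. McIntosh, Y. Meyer, L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes, Ann. of Math. 116 (1982).

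\bibitem{DH} J. M. Daniels-Holgate, Non-uniqueness in mean curvature flow: non-canonical solutions via the parabolic Allen--Cahn, arXiv:2510.06979.

\bibitem{EZ} C. M. Elliott, S. Zheng, On the Cahn--Hilliard equation, Arch. Rational Mech. Anal. 96 (1986).

\bibitem{ES} J. Escher, G. Simonett, A center manifold analysis for the Mullins--Sekerka model, J. Differential Equations 143 (1998).

\bibitem{FHLS} J. Fischer, S. Hensel, T. Laux, T. M. Simon, A weak-strong uniqueness principle for the Mullins--Sekerka equation, arXiv:2404.02682.

\bibitem{GLSS} H. Garcke, K. F. Lam, E. Sitka, V. Styles, A Cahn--Hilliard--Darcy model for tumour growth with chemotaxis and active transport, Math. Models Methods Appl. Sci. 26 (2016).

\bibitem{GI} Y. Giga, K. Ito, On pinching of curves moved by surface diffusion, Commun. Appl. Anal. 2 (1998).

\bibitem{HZO} A. Hawkins-Daarud, K. G. van der Zee, J. T. Oden, Numerical simulation of a thermodynamically consistent four-species tumor growth model, Int. J. Numer. Methods Biomed. Eng. 28 (2012).

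\bibitem{HS} S. Hensel, K. Stinson, Weak solutions of Mullins--Sekerka flow as a Hilbert space gradient flow, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{IW} T. Ilmanen, B. White, Fattening in mean curvature flow, arXiv:2406.18703.

\bibitem{Le} N. Q. Le, A Gamma-convergence approach to the Cahn--Hilliard equation, Calc. Var. Partial Differential Equations 32 (2008).

\bibitem{LM} G. P. Leonardi, S. Masnou, Locality of the mean curvature of rectifiable varifolds, Adv. Calc. Var. 2 (2009), 17--42.

\bibitem{LS} S. Luckhaus, T. Sturzenhecker, Implicit time discretization for the mean curvature flow equation, Calc. Var. Partial Differential Equations 3 (1995).

\bibitem{Pego} R. L. Pego, Front migration in the nonlinear Cahn--Hilliard equation, Proc. Roy. Soc. London Ser. A 422 (1989).

\bibitem{Ram} R. Ramani, A sharp--diffuse interface model for intermittent and isolated topological transitions, arXiv:2608.24030.

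\bibitem{RS} E. Rocca, R. Scala, A rigorous sharp interface limit of a diffuse interface model related to tumor growth, J. Nonlinear Sci. 27 (2017).

\bibitem{Rog} M. R\"oger, Existence of weak solutions for the Mullins--Sekerka flow, SIAM J. Math. Anal. 37 (2005).

\bibitem{RT} M. R\"oger, Y. Tonegawa, Convergence of phase-field approximations to the Gibbs--Thomson law, Calc. Var. Partial Differential Equations 32 (2008).

\bibitem{Sch} R. Sch\"atzle, Hypersurfaces with mean curvature given by an ambient Sobolev function, J. Differential Geom. 58 (2001).

\bibitem{Tem} R. Temam, Infinite-Dimensional Dynamical Systems in Mechanics and Physics, 2nd ed., Springer, 1997.

\bibitem{Ton1} Y. Tonegawa, Phase field model with a variable chemical potential, Proc. Roy. Soc. Edinburgh Sect. A 132 (2002).

\bibitem{Ton2} Y. Tonegawa, A diffused interface whose chemical potential lies in a Sobolev space, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005), 487--510.

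\bibitem{White} B. White, Evolution of curves and surfaces by mean curvature, Proceedings of the ICM, Beijing, 2002; arXiv:math/0212407.

\end{thebibliography}

\end{document}
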